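# The Joseph–Lundgren diagram without symmetry: the Gelfand problem in star-shaped domains of $\mathbb R^3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $-\Delta u=\lambda e^u$ with zero Dirichlet data in strictly star-shaped domains of $\mathbb R^3$, a class that includes all smooth bounded convex domains. In every such domain we describe all unbounded sequences of solutions and prove that a singular solution exists. For an open dense set of domains we determine the bifurcation diagram. The branch starting at $(0,0)$ is a smooth curve that converges to a singular solution $(\lambda^*,u^*)$, and $\lambda$ oscillates infinitely often about $\lambda^*$ along it. In particular there are infinitely many classical solutions at $\lambda=\lambda^*$. We also prove that entire solutions with linear energy growth are radial.

## 1. Introduction

The Gelfand problem is
$$-\Delta u=\lambda e^u\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega,\qquad\lambda>0.\tag{G}$$
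In the unit ball of $\mathbb R^3$ its solutions form one curve. The curve starts at $(0,0)$, oscillates infinitely often about $\lambda=2$, and converges to the singular solution $-2\log|x|$ [G]. Joseph and Lundgren [JL] obtained this picture in dimensions $3\le N\le9$, and Miyamoto [M] extended it to general supercritical nonlinearities. These are ODE results. As noted in [M], in other domains the location of the turning points is undetermined, and the existence of infinitely many solutions for one value of the parameter is open.

### Previous results

To my knowledge, the best results without symmetry are the following.

* **Turning points.** Dancer [D], Dancer–Farina [DF] and Figalli–Zhang [FZ] proved Liouville theorems and a priori bounds for solutions of bounded Morse index when $3\le N\le 9$. These give infinitely many turning or bifurcation points. They do not identify a limit of the branch or give infinite multiplicity.
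* **Singular solutions.** For $3\le N\le 9$ these were obtained by perturbation methods, for instance near the ball (Rébaï [Re], Dávila–Dupaigne [DD]).
* **Blow-up in dimension three.** Building on Da Lio [DL], Da Lio and Hyder [DH] proved that sequences of bounded energy concentrate on an $\mathcal H^1$-null set. The underlying small-energy theorem was recently extended to all dimensions [FWWW]. The concentration set is discrete if one *assumes* $\int_{B_r}|\nabla u|^2\le Cr$ on all balls. Under that assumption, smooth entire solutions equal $-2\log(1+|x|)+O(1)$ [DH]. Bidaut-Véron and Véron [BV] had obtained asymptotics assuming $e^u\le C|x|^{-2}$.

### New results

For a positive $\rho\in C^4(S^2)$ let
$$\Omega_\rho=\{r\theta:\ \theta\in S^2,\ 0\le r<\rho(\theta)\}.$$
Every bounded convex $C^4$ domain containing the origin has this form.

A *singular solution* of (G) is a pair $(\lambda,u)$ that solves (G) classically on $\overline\Omega\setminus S$, where $S\subset\Omega$ is finite and nonempty, and satisfies
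$$\lambda e^{u(x)}|x-p|^2\to2\qquad\text{as }x\to p\in S.$$
We set $u=+\infty$ on $S$. Such a $u$ is a weak solution in $H^1_0(\Omega)$.

**Theorem 1 (the bifurcation diagram).** There is a set $\mathcal G$, open in $C^4(S^2)$ and dense among the positive functions of $C^m(S^2)$ for every $4\le m\le\infty$, such that the following holds in $\Omega_\rho$ for all $\rho\in\mathcal G$.

(a) There are finitely many singular solutions $(\lambda_j^*,u_j^*)$, $1\le j\le J$. The number $J$ is odd, and each $u_j^*$ has exactly one singular point.

(b) For some $\tau_0$, the classical solutions with $\tau:=\|u\|_\infty+\log\lambda>\tau_0$ form exactly $J$ disjoint smooth curves parametrized by $\tau$. The $j$-th curve converges to $(\lambda_j^*,u_j^*)$, and along it
$$\lambda=\lambda_j^*+e^{-\tau/4}\Big(A_j\cos\big(\tfrac{\sqrt7}{4}\tau+\vartheta_j\big)+o(1)\Big),\qquad A_j>0.$$
In particular, **(G) has infinitely many classical solutions for $\lambda=\lambda_j^*$.**

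(c) The classical solutions form a smooth one-dimensional manifold. It consists of a curve joining $(0,0)$ to a singular solution, $(J-1)/2$ curves joining the other singular solutions in pairs, and at most finitely many closed loops.

The next results need no genericity. Let $U$ be the radial solution of $-\Delta U=e^U$ in $\mathbb R^3$ with $U(0)=0$, and put
$$U_\varepsilon(x)=U(x/\varepsilon)-2\log\varepsilon\quad(\varepsilon>0),\qquad U_0(x)=\log(2/|x|^2).$$

**Theorem 2 (compactness).** Let $\rho_n\to\rho>0$ in $C^4$. Let $(\lambda_n,u_n)$ be classical or singular solutions in $\Omega_{\rho_n}$ with $\sup u_n\to\infty$, and put $w_n=u_n+\log\lambda_n$. Then there is a singular solution $(\lambda,u)$ in $\Omega_\rho$, with singular set $S$, such that along a subsequence:

* $\lambda_n\to\lambda>0$, and $u_n\to u$ in $C^2$ away from $S$;
* for each $p\in S$ there are points $p_n\to p$ with $\varepsilon_n:=e^{-w_n(p_n)/2}\to0$ and
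$$|w_n(x)-U_{\varepsilon_n}(x-p_n)|\le C|x-p_n|\qquad\text{for }0<|x-p_n|\le r_0.$$

Here $C$ and $r_0>0$ are independent of $n$. The $C^2$ convergence holds up to the boundary, after identifying the domains by diffeomorphisms tending to the identity.

**Corollary 3.** In every $\Omega_\rho$, problem (G) has a singular solution that is a limit of classical solutions on the continuum starting at $(0,0)$. Moreover every classical solution satisfies $\|u\|_\infty\le\frac{4\pi}{\sqrt7}\operatorname{ind}(u)+C(\Omega_\rho)$, where $\operatorname{ind}$ is the Morse index.

**Theorem 4 (entire solutions).** Let $w\in C^2(\mathbb R^3)$ solve $-\Delta w=e^w$ with $\liminf_{R\to\infty}R^{-1}\int_{B_R}|\nabla w|^2<\infty$. Then $w$ is a translate of $U_\varepsilon$ for some $\varepsilon>0$.

The growth rate $R$ cannot be replaced by $R\log R$, because of the planar solution $\log\big(8/(1+x_1^2+x_2^2)^2\big)$. I do not prove infinite multiplicity for $\rho\notin\mathcal G$, and I do not treat dimensions $4\le N\le9$.

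### Method

The main obstacle to compactness is concentration along lines. Lemma 3.1 excludes it by a Pohozaev identity in which the one uncontrolled term has a favourable sign. Proposition 6.1 supplies the required energy bound and excludes boundary blow-up.

Several tools are borrowed:

* the monotonicity formula (see e.g. [W]) and point selection [PQS];
* comparison of two almost conical points [CN];
* the balancing condition, which parallels that for harmonic maps [BCL];
* moving planes for slowly decaying solutions [Z];
* gluing in weighted spaces [MP] and domain transversality [ST].

## 2. Preliminaries

With $w=u+\log\lambda$ the equation becomes
$$-\Delta w=e^w.\tag{2.1}$$
It is invariant under $w\mapsto w(x+r\,\cdot)+2\log r$. A *solution* of (2.1) in an open set $D\subset\mathbb R^3$ will mean a classical solution off a locally finite set $S$, possibly empty, with $w(x)-U_0(x-p)\to0$ at each $p\in S$.

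Scaled elliptic estimates give $|x-p|^j\,\nabla^j\big(w-U_0(\cdot-p)\big)\to0$. Hence $w\in H^1_{loc}$, and (2.1) holds in distributions. The stress tensor
$$T=\big(\tfrac12|\nabla w|^2-e^w\big)I-\nabla w\otimes\nabla w$$
is divergence free off $S$ and is $O(|x-p|^{-2})$ near $p\in S$. Its flux through small spheres about $p$ tends to that of $U_0$, which vanishes by symmetry. So $\operatorname{div}T=0$ in all of $D$, and this identity may be tested with Lipschitz vector fields. In particular
$$\int_{\partial B}T\nu=0\tag{2.2}$$
for every ball $B\Subset D$ whose boundary avoids $S$.

### Monotonicity

For $B_r(x)\Subset D$ define the scale-invariant quantities
$$E(x,r)=\frac1r\int_{B_r(x)}\Big(\frac12|\nabla w|^2-e^w\Big)+\frac2{r^2}\int_{\partial B_r(x)}(w+2\log r),\qquad Z_x(y)=(y-x)\cdot\nabla w(y)+2.$$
We have
$$\int_{B_r}\big(\tfrac12|\nabla w|^2-3e^w\big)=r\int_{\partial B_r}T\nu\cdot\nu,\qquad\int_{B_r}e^w=-\int_{\partial B_r}w_r.$$
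So the two terms of $E$ have $r$-derivatives $r^{-1}\int_{\partial B_r}(w_r^2+2w_r/r)$ and $2r^{-2}\int_{\partial B_r}(w_r+2/r)$. Adding them gives
$$E(x,R)-E(x,r)=\int_{B_R(x)\setminus B_r(x)}\frac{Z_x^2}{|y-x|^3}\,dy.\tag{2.3}$$
The same two identities give
$$E(0,1)=\int_{S^2}(T\nu\cdot\nu-2w_r+2w).\tag{2.4}$$
For $U_0$ this equals $\Theta:=8\pi\log2$. Hence $E(p,0+)=\Theta$ at every singular point.

We call $w$ *$\Lambda$-bounded* in $D$ if $E(x,r)\le\Lambda$ whenever $B_r(x)\Subset D$. We call $w$ *$\delta$-pinched at $(x,r)$* if $E(x,4r)-E(x,r/4)\le\delta$.

### Peaks

The function $\varepsilon(x)=e^{-w(x)/2}$ is continuous and vanishes exactly on $S$. For $K\ge4$, call $x$ a *$K$-peak* if $\varepsilon(y)\ge\varepsilon(x)/2$ for all $y\in D$ with $|y-x|\le K\varepsilon(x)$. A *peak* is a $4$-peak. Singular points are $K$-peaks. For the Dirichlet problem we use this definition with $D=\overline\Omega$.

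**(P1)** *If $D\cap\overline B_{2K\varepsilon(x_0)}(x_0)$ is compact, it contains a $K$-peak $x$ with $\varepsilon(x)\le\varepsilon(x_0)$.*

Indeed, from a point that is not a $K$-peak we can halve $\varepsilon$ by moving a distance at most $K\varepsilon$. This process either stops or converges to a singular point.

**(P2)** *There is a universal $C_0$ such that, if $x$ is a peak with $B_{2\varepsilon(x)}(x)\subset D$, then $|Z_x|\le C_0$ on $B_{\varepsilon(x)}(x)$ and $E(x,r)\ge-C_0$ for $r\ge\varepsilon(x)$.*

At a singular point $E\ge\Theta$. At any other peak, the rescaling $W$ by $\varepsilon(x)$ satisfies $W(0)=0$, $W\le\log4$ and $|\Delta W|\le4$ in $B_2$. Harnack's inequality bounds $W$ in $C^1(\overline B_1)$, and (2.3) finishes the proof.

### The radial solution

Put $\omega=\sqrt7/2$ and $\alpha=-\frac12+i\omega$, so that $\alpha^2+\alpha+2=0$. In the variable $t=\log r$, the function $\phi=U-U_0$ solves the damped oscillator equation $\ddot\phi+\dot\phi+2(e^\phi-1)=0$. All its orbits tend to the focus $0$. This gives the classical expansion (see [G, JL])
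$$U=U_0+\operatorname{Re}(a\,r^\alpha)+O(r^{-1})\quad(r\to\infty),\qquad a\in\mathbb C\setminus\{0\},\tag{2.5}$$
which may be differentiated. We also need
$$q_*:=\sup r^2e^{U}<4.\tag{2.6}$$
To see this, put $q=r^2e^U$ and $m=-rU'$. Then $\dot q=q(2-m)$ and $\dot m=q-m$. The function $g=3m-m^2/2-q$ satisfies $\dot g+g=m^2/2$ and $g(-\infty)=0$, so $g>0$. At a critical point of $q$ we have $m=2$, hence $q<4$. Since $q$ tends to $0$ and $2$ at the two ends, (2.6) follows.

## 3. Almost homogeneous solutions

**Lemma 3.1.** There is $c_0>0$ such that every solution in $B_2$ and every unit vector $e$ satisfy
$$\int_{B_2}\big(Z_0^2+|\partial_ew|^2\big)\ge c_0.$$

*Proof.* Suppose the integral tends to $0$ along a sequence of solutions; we omit the index. After rotations, $e=e_3$. Use cylindrical coordinates $(s,\varphi,z)$. Then $w_z\to0$ and $sw_s+2=Z_0-zw_z\to0$ in $L^2(B_2)$.

Fix $0\le\eta\in C_c^\infty(-1,1)$ with $\int\eta=1$. If $g(s)$ is smooth, constant near $0$ and zero for $s\ge1$, then
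$$\int e^wg(s)\eta(z)=\int(w_sg'\eta+w_zg\eta')\longrightarrow\int_0^1\Big(-\frac2s\Big)g'\,2\pi s\,ds=4\pi g(0).\tag{3.1}$$
Let $\chi(s)$ be such a function, nonincreasing, with $\chi(0)=1$. Testing $\operatorname{div}T=0$ with $\chi(s)\eta(z)(x_1,x_2,0)$ gives
$$0=\int\eta\Big[\big(\tfrac12w_z^2-e^w\big)(2\chi+s\chi')+\tfrac12s\chi'\big(s^{-2}w_\varphi^2-w_s^2\big)\Big]-\int\eta'\chi\,sw_sw_z.$$
The term containing $w_\varphi$ is nonpositive. The terms containing $w_z$ tend to $0$. By (3.1), the term containing $e^w$ tends to $-8\pi$. Finally,
$$-\frac12\int\eta\,s\chi'w_s^2\longrightarrow-\frac12\int_0^1s\chi'\frac4{s^2}\,2\pi s\,ds=4\pi.$$
Thus $0\le-8\pi+4\pi$, a contradiction. ∎

**Lemma 3.2.** For all $\Lambda,\eta>0$ there is $\delta=\delta(\Lambda,\eta)>0$ with the following property. If $w$ is a $\Lambda$-bounded solution in $B_5$ that is $\delta$-pinched at $(0,1)$, then
$$|w-U_0|\le\eta\ \text{ on }S^2\qquad\text{and}\qquad|E(0,1)-\Theta|\le\eta.$$

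*Proof.* Let $w_n$ be $\Lambda$-bounded and $\delta_n$-pinched with $\delta_n\to0$. By (2.3), $Z_0\to0$ in $L^2(B_4\setminus B_{1/4})$. By (2.4), it suffices to show that a subsequence converges to $U_0$ in $C^1_{loc}(A)$, where $A=\{1/3<|x|<3\}$.

*Step 1: $w_n$ is bounded above on $A$ for large $n$.* Otherwise (P1) gives, along a subsequence, peaks $y_n$ with $0.3\le|y_n|\le3.1$ and $\varepsilon_n=\varepsilon(y_n)\to0$. Put
$$I_n(r)=r^{-3}\int_{B_{2r}(y_n)}Z_{y_n}^2.$$
For fixed $r_1<10^{-2}$, Fubini's theorem, (2.3) and (P2) give
$$\int_{r_1}^{10^{-2}}I_n(r)\frac{dr}r\le\frac83(\Lambda+C_0)+C\frac{\varepsilon_n^3}{r_1^3}.$$
Fix $r_1$ small, depending on $\Lambda$. Then for large $n$ there is $r_n\in[r_1,10^{-2}]$ with $I_n(r_n)\le c_0/4$.

Now $y_n\cdot\nabla w_n=Z_0-Z_{y_n}$. With $e_n=y_n/|y_n|$ it follows that
$$\frac1{r_n}\int_{B_{2r_n}(y_n)}|\partial_{e_n}w_n|^2\le\frac2{0.09}\Big(r_n^2I_n(r_n)+\frac1{r_1}\int_{B_4\setminus B_{1/4}}Z_0^2\Big)\le\frac{c_0}4+o(1).$$
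The rescaling of $w_n$ at $(y_n,r_n)$ therefore contradicts Lemma 3.1.

*Step 2: convergence.* By Step 1 and Harnack's inequality, a subsequence either converges smoothly on compact subsets of $A$ or tends locally uniformly to $-\infty$. For a nonzero radial $0\le g\in C_c^\infty(A)$,
$$\int e^{w_n}g=\int(w_n)_r\,g'\longrightarrow-\int\frac2r\,g'=\int\frac{2g}{r^2}>0.$$
So the first alternative holds. The limit has $Z_0=0$, so it equals $-2\log r+v(\theta)$ with $\Delta_{S^2}v+e^v=2$.

*Step 3: balancing.* The metric $\frac12e^vg_{S^2}$ has curvature $1$, so it is the pullback of $g_{S^2}$ by a Möbius map. After a rotation,
$$v=\log2+\log(1-b^2)-2\log(1-b\theta_3),\qquad0\le b<1.$$
Identity (2.2) on $S^2$ passes to the limit. It reads $\int_{S^2}\big[(\frac12|\nabla v|^2-e^v)\theta+2\nabla v\big]=0$. Since $\int\nabla v=2\int v\theta=\int e^v\theta$, we obtain
$$\int_{S^2}\big(\tfrac12|\nabla v|^2+2v\big)\theta_3=0.$$
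If $b>0$, both $v$ and $|\nabla v|^2=4b^2(1-\theta_3^2)/(1-b\theta_3)^2$ are larger at height $\theta_3\in(0,1)$ than at height $-\theta_3$. The integral would then be positive. Hence $b=0$, and the limit is $U_0$. ∎

## 4. Decay rates and entire solutions

Fix $\gamma=1.56$. Note that $\gamma<\gamma_*:=(\sqrt{17}-1)/2$, the positive root of $x^2+x=4$.

**Lemma 4.1.** (i) If $0$ is a singular point of a solution $w$, then $\nabla^j(w-U_0)=O(|x|^{\gamma-j})$ as $x\to0$, for every $j\ge0$.

(ii) If $w$ is an entire solution and $w-U_0\to0$ at infinity, then $w-U_0=O(|x|^{-1/3})$ at infinity.

*Proof.* The function $\phi(t,\theta)=(w-U_0)(e^t\theta)$ solves
$$\phi_{tt}+\phi_t+\Delta_\theta\phi+2(e^\phi-1)=0$$
and tends to $0$ at the relevant end. Near that end, elliptic estimates bound $\phi$ and its derivatives at time $t$ by $CN(t)$, where $N(t)=\sup_{|s-t|\le1}\|\phi(s)\|_{L^2(S^2)}$.

Put $y_0=\int\phi$ and $y_1=\int\phi\,\theta$. Let $h(t)$ be the $L^2$ norm of the projection of $\phi(t)$ onto spherical harmonics of degree at least $2$. The equation gives
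$$\ddot y_0+\dot y_0+2y_0=O(N^2),\qquad\ddot h+\dot h-4h\ge-CN^2\ \text{ where }h>0.$$
For $y_1$ we use (2.2), which reads
$$\int_{S^2}\Big[\big(\tfrac12|\nabla_\theta\phi|^2-\tfrac12(\phi_t-2)^2-2e^\phi\big)\theta-(\phi_t-2)\nabla_\theta\phi\Big]=0.$$
Since $\int\nabla_\theta\phi=2y_1$, this gives $\dot y_1+y_1=O(N^2)$.

(i) Let $M(t)=\sup_{s\le t}\|\phi(s)\|_{L^2}$. For $s\le t$, variation of constants from $-\infty$ gives $|y_0(s)|+|y_1(s)|\le CM(t+1)^2$. The maximum principle gives $h(s)\le e^{\gamma_*(s-t)}M(t)+CM(t+1)^2$. Hence
$$M(t-k)\le\big(e^{-\gamma_*k}+CM(t+1)\big)M(t+1).$$
Fix $k$ large. For all sufficiently negative $t$ the first factor is at most $e^{-\gamma(k+1)}$. Iteration proves (i).

(ii) Let $M(t)=\sup_{s\ge t}\|\phi(s)\|_{L^2}$. In the same way,
$$M(t+k)\le C\big(e^{-k/2}+M(t-1)\big)M(t-1).$$
For fixed large $k$ and all large $t$, the right side is at most $e^{-(k+1)/3}M(t-1)$. Iteration proves (ii). ∎

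**Proposition 4.2.** A classical $\Lambda$-bounded solution in $\mathbb R^3$ is a translate of $U_\varepsilon$ for some $\varepsilon>0$.

*Proof.* The monotone quantity $E(0,r)$ has a finite limit as $r\to\infty$. Lemma 3.2, applied at large scales, gives $w-U_0\to0$ at infinity. By Lemma 4.1, $w-U_0=O(|x|^{-1/3})$.

We use moving planes. Let $H_\mu=\{x_1>\mu\}$, let $x^\mu$ be the reflection of $x$ in $\partial H_\mu$, and put $f_\mu(x)=w(x^\mu)-w(x)$. Then $-\Delta f_\mu=c_\mu f_\mu$ with $c_\mu>0$, and $c_\mu\le e^w$ wherever $f_\mu<0$. Also $f_\mu=O(|x|^{-1/3})$.

The first Dirichlet eigenvalue of a hemisphere is $2$. Choose a larger spherical cap about $e_1$ with first eigenvalue $31/16$ and eigenfunction $\sigma>0$. Then $h=|x|^{-1/4}\sigma(x/|x|)$ satisfies $-\Delta h=\frac{17}8|x|^{-2}h$.

Given $\mu_0$, choose $R$ so that on $H_{\mu_0}\setminus B_R$ we have $|x|^2e^w<17/8$ and $\sigma(x/|x|)\ge c>0$. Then for $\mu\ge\mu_0$,
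$$f_\mu\ge0\ \text{ in }H_\mu\cap\overline B_R\quad\Longrightarrow\quad f_\mu\ge0\ \text{ in }H_\mu.\tag{4.1}$$
Indeed, $g=f_\mu/h$ tends to $0$ at infinity. At a negative minimum of $g$ in $H_\mu\setminus\overline B_R$ we would have
$$0\le\Delta g+2h^{-1}\nabla h\cdot\nabla g=\big(\tfrac{17}8|x|^{-2}-c_\mu\big)g<0.$$

By (4.1) with $\mu_0=0$, we have $f_\mu\ge0$ for all large $\mu$. For very negative $\mu$ we have $f_\mu(0)<0$. Let $\mu_*$ be the smallest number such that $f_\mu\ge0$ in $H_\mu$ for all $\mu\ge\mu_*$.

Suppose $f_{\mu_*}\not\equiv0$. The strong maximum principle and Hopf's lemma give $f_{\mu_*}>0$ in $H_{\mu_*}$ and $\partial_1f_{\mu_*}>0$ on $\partial H_{\mu_*}$. So the hypothesis of (4.1), with $\mu_0=\mu_*-1$, holds for all $\mu$ near $\mu_*$. This contradicts the choice of $\mu_*$.

Thus $w$ has a plane of symmetry normal to every direction. All these planes pass through the circumcentre of the compact set where $w$ is maximal. So $w$ is radial about that point, and ODE uniqueness concludes the proof. ∎

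**Proof of Theorem 4.** The spherical mean $\bar w(r)$ about any point is decreasing. Jensen's inequality then gives $-r^2\bar w'\ge r^3e^{\bar w}/3$. Hence $(e^{-\bar w})'\ge r/3$, and $\bar w+2\log r\le\log6$. Therefore
$$E(x,R)\le\frac1{2R}\int_{B_R(x)}|\nabla w|^2+8\pi\log6.$$
Let $R\to\infty$ along a suitable sequence and use (2.3). This shows that $w$ is $\Lambda$-bounded for some $\Lambda$, so Proposition 4.2 applies. ∎

## 5. The structure of a blow-up point

Call $\beta$ *admissible* if
$$1<\beta<1.05\qquad\text{and}\qquad\beta^2+\beta+q_*<6.$$
By (2.6), the admissible numbers form a nonempty open interval. Fix one. With $r=|x|$, define
$$\|\psi\|_X=\sum_{j=0}^2\big\|r^{j-\beta-3/2}\nabla^j\psi\big\|_{L^2},\qquad\|f\|_Y=\big\|r^{1/2-\beta}f\big\|_{L^2}.\tag{5.1}$$
Write $\psi=e^{\beta t}z(t,\theta)$ with $t=\log r$. Then $\|\psi\|_X$ is equivalent to $\|z\|_{H^2(\mathbb R\times S^2)}$. By Sobolev embedding,
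$$|\psi|\le Cr^\beta\|\psi\|_X.\tag{5.2}$$

**Lemma 5.1.** Let $V=e^{U_\varepsilon}$ with $\varepsilon\ge0$, or $V=se^{U_0}$ with $0\le s\le1$. Every $\psi$ on $\mathbb R^3\setminus\{0\}$ with $\|\psi\|_X<\infty$ satisfies
$$\|\psi\|_X\le C\|(\Delta+V)\psi\|_Y,$$
with $C$ independent of $\varepsilon$. For $V=0$ the operator is an isomorphism between the two weighted spaces.

*Proof.* In terms of $z$ we must prove $\|z\|_{H^2}\le C\|Pz\|_{L^2}$, where
$$Pz=z_{tt}+(2\beta+1)z_t+\Delta_\theta z+(\beta^2+\beta+r^2V)z.$$
Changing $\varepsilon>0$ only translates $t$. By density we may assume that $z$ is smooth with compact support. Since $V$ is radial, $P$ preserves the degree of spherical harmonics.

On degrees $\ell\ge2$ we have $-\int zPz\ge(6-\beta^2-\beta-q_*)\int z^2$.

On degrees $\ell=0,1$, $P$ is the ordinary differential operator
$$\partial_t^2+(2\beta+1)\partial_t+\big(\beta^2+\beta-\ell(\ell+1)+r^2V\big).$$
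Since $\beta>1$, the last coefficient has positive limits at both $t=\pm\infty$. Both limiting equations are therefore exponentially stable forward in time. Hence the propagator from $t'$ to $t\ge t'$ is bounded by $Ce^{-c(t-t')}$. Duhamel's formula and Young's inequality give $\|z\|_{L^2}\le C\|Pz\|_{L^2}$ on these degrees as well.

Elliptic estimates upgrade the $L^2$ bound to the $H^2$ bound.

For $V=0$, take the Fourier transform in $t$. The symbol $(\beta+ik-\ell)(\beta+ik+\ell+1)$ has modulus at least $c(1+k^2+\ell^2)$, so $P$ is invertible. ∎

**Proposition 5.2.** Let $w_n$ be $\Lambda$-bounded solutions in $B_R(p)$. Suppose $x_n\to p$ and $w_n(x_n)\to\infty$. Along a subsequence there are points $p_n\to p$ with $\varepsilon_n=\varepsilon(p_n)\to0$ such that
$$\psi_n:=w_n(p_n+\cdot)-U_{\varepsilon_n}$$
has the following property. For each admissible $\beta$ there is $r_0=r_0(\Lambda,R,\beta)>0$ such that the $X$-norms of $\psi_n$ on $B_{r_0}$ are bounded for large $n$.

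*Proof. The core.* By (P1) we may assume that $x_n$ is a $K_n$-peak with $K_n\to\infty$. If infinitely many $x_n$ are singular, pass to those and take $p_n=x_n$.

Otherwise, the rescalings at $(x_n,\varepsilon(x_n))$ subconverge in $C^2_{loc}$ to a classical $\Lambda$-bounded entire solution. By Proposition 4.2 this is a translate of some $U_\varepsilon$, so it has a nondegenerate maximum. Hence $w_n$ has a local maximum point $p_n\to p$ such that the rescalings at $(p_n,\varepsilon_n)$ converge to $U$ in $C^2_{loc}$.

In both cases $\psi_n$ has finite $X$-norm near $0$. In the first case this follows from Lemma 4.1(i). In the second, $\psi_n$ is smooth with $\psi_n(0)=0$ and $\nabla\psi_n(0)=0$.

*The neck.* Fix $\eta>0$. Let $\delta=\delta(\Lambda,\eta)$ and $\delta'=\delta(\Lambda,\delta/2)$ be given by Lemma 3.2. By (2.4) and (2.5), we can fix $K$ such that $|U-U_0|\le\eta$ outside $B_K$ and, for large $n$,
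$$E(p_n,r)\ge\Theta-\delta/2\qquad\text{for }r\ge K\varepsilon_n.$$
Since also $E\le\Lambda$, the function $w_n$ is $\delta'$-pinched at $(p_n,16^{-j}R/10)$ for some $0\le j\le j_0(\Lambda,\eta)$. Put $r_1=16^{-j_0}R/10$. Lemma 3.2 and monotonicity give $E(p_n,r_1)\le\Theta+\delta/2$.

Thus $w_n$ is $\delta$-pinched at $(p_n,r)$ for *every* $r\in(4K\varepsilon_n,r_1/4]$. By Lemma 3.2, $|\psi_n|\le2\eta$ for $4K\varepsilon_n<|x|\le r_1/4$. Together with the convergence in the core, this gives
$$|\psi_n|\le2\eta\quad\text{on }B_{r_1/4}\quad\text{for large }n.$$

*The weighted bound.* We have
$$(\Delta+e^{U_{\varepsilon_n}})\psi_n=-e^{U_{\varepsilon_n}}(e^{\psi_n}-1-\psi_n)=O\big(\eta\,r^{-2}|\psi_n|\big).$$
Let $\chi\in C_c^\infty(B_{r_1/4})$ equal $1$ on $B_{r_1/8}$. The functions $\psi_n$ are bounded in $C^1$ on $\operatorname{supp}\nabla\chi$. So Lemma 5.1 gives
$$\|\chi\psi_n\|_X\le C\eta\|\chi\psi_n\|_X+C(r_1).$$
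Choose $\eta$ with $C\eta\le1/2$, and put $r_0=r_1/8$. ∎

## 6. Star-shaped domains

Let $\Omega=\Omega_\rho$ and $d(x)=\operatorname{dist}(x,\partial\Omega)$. All constants in this section are locally uniform in $\rho\in C^4$.

**Proposition 6.1.** Every classical or singular solution of (G) satisfies $\lambda\le C$ and
$$E(x,d(x))\le C+4\pi\log\big(\lambda\,d(x)^2\big)\qquad\text{for all }x\in\Omega.\tag{6.1}$$
In particular $w$ is $\Lambda$-bounded with $\Lambda=\Lambda(\Omega)$. Moreover, there are $C_1,c_1>0$ such that
$$u(x_0)\ge C_1\quad\Longrightarrow\quad\lambda\ge c_1\ \text{ and }\ d(x_0)\ge c_1.\tag{6.2}$$

*Proof.* We have $u>0$. Testing with the first Dirichlet eigenfunction gives $\lambda\le\lambda_1(\Omega)$.

Put $G=\lambda(e^u-1)$. The tensor $T+\lambda I$ is divergence free, and $(T+\lambda I)\nu=-\frac12|\nabla u|^2\nu$ on $\partial\Omega$. Test it with the field $y$ and use $\int|\nabla u|^2=\lambda\int ue^u$. This gives Pohozaev's identity
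$$\frac12\int_{\partial\Omega}|\nabla u|^2\,y\cdot\nu=\lambda\int_\Omega\Big(3(e^u-1)-\frac12ue^u\Big)\le C.$$
Since $y\cdot\nu\ge c>0$, we obtain
$$\int_{\partial\Omega}|\nabla u|^2\le C.\tag{6.3}$$

Fix $x\in\Omega$, write $d=d(x)$, and put
$$Q=\int_\Omega\frac{e^{w(y)}}{\max(|y-x|,d)}\,dy.$$
Let $\tilde u$ be the extension of $u$ by zero. Green's formula gives, for $\zeta\notin\partial\Omega\cup S$,
$$4\pi\tilde u(\zeta)=\int_\Omega\frac{e^w}{|y-\zeta|}-\int_{\partial\Omega}\frac{|\nabla u|}{|y-\zeta|}.\tag{6.4}$$
Choose $\zeta\notin\overline\Omega$ with $|\zeta-x|\le2d$ and $\operatorname{dist}(\zeta,\partial\Omega)\ge cd$. Then $\tilde u(\zeta)=0$ and $|y-\zeta|\le3\max(|y-x|,d)$. By (6.3), (6.4) and Cauchy–Schwarz,
$$Q\le3\int_{\partial\Omega}\frac{|\nabla u|}{|y-\zeta|}\le C(1+|\log d|)^{1/2}.\tag{6.5}$$
Averaging (6.4) over $\partial B_d(x)$ shows that the mean of $u$ on this sphere is at most $Q/4\pi$.

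Next test $T+\lambda I$ with the bounded field $(y-x)/\max(|y-x|,d)$. With $r=|y-x|$, (6.3) gives
$$\frac1d\int_{B_d(x)}\Big(\frac12|\nabla u|^2-3G\Big)+\int_{\Omega\setminus B_d(x)}\frac{u_r^2-2G}{r}\le C.$$
Hence $\frac1{2d}\int_{B_d(x)}|\nabla u|^2\le C+3Q$. Altogether,
$$E(x,d)\le C+5Q+8\pi\log(\lambda d^2).$$
Since $\lambda$ and $d$ are bounded above, (6.5) now gives (6.1).

To prove (6.2), use (P1) to find a peak $x\in\overline\Omega$ with $u(x)\ge u(x_0)$ and $|x-x_0|\le8\varepsilon(x_0)$. Write $\varepsilon=\varepsilon(x)$.

Suppose $d(x)\le2\varepsilon$. In $B_{4\varepsilon}(x)$ we have $\Delta\tilde u\ge-4\varepsilon^{-2}$ and $\tilde u\le u(x)+\log4$. Also $\tilde u$ vanishes on a fixed fraction $c$ of this ball. The mean value inequality gives $u(x)\le(1-c)(u(x)+\log4)+C$. This is impossible if $C_1$ is large.

So $d(x)>2\varepsilon$. By (P2) and (6.1), $\lambda d(x)^2\ge c$. Thus both $\lambda$ and $d(x)$ are bounded below. Finally, $|x-x_0|\le8\lambda^{-1/2}e^{-C_1/2}$, which is at most $d(x)/2$ if $C_1$ is large. ∎

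**Proof of Theorem 2.** By Proposition 6.1, a subsequence has $\lambda_n\to\lambda>0$. The $w_n$ are $\Lambda$-bounded, and $u_n\le C_1$ within distance $c_1$ of the boundary.

Apply Proposition 5.2, with $R=c_1/2$, at a limit $p$ of points where $w_n\to\infty$. By (5.2), after halving $r_0$,
$$|w_n-U_{\varepsilon_n}(\cdot-p_n)|\le C|x-p_n|^\beta\quad\text{in }B_{r_0}(p_n),$$
and $r_0$ does not depend on $p$. If $w_n$ is still unbounded outside the balls $B_{r_0/2}(p)$ already chosen, pass to a further subsequence and repeat. The chosen points are $r_0/2$-separated, so the process stops with a finite set $S$.

Away from $S$ the $u_n$ are bounded, so a subsequence converges in $C^2$. The limit satisfies $|w-U_0(\cdot-p)|\le C|x-p|^\beta$ near each $p\in S$. It is therefore a singular solution. ∎

**Proof of Corollary 3.** The equation $u=\lambda(-\Delta)^{-1}e^u$ has an unbounded continuum of solutions in $[0,\infty)\times C(\overline\Omega)$ containing $(0,0)$ [Ra]. Since $\lambda$ is bounded, $\sup u$ is unbounded on it. Theorem 2 gives the singular solution.

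If the index bound fails along a sequence, then $\|u_n\|_\infty\to\infty$. Apply Theorem 2 and choose $p\in S$ with $\|u_n\|_\infty=2\log(1/\varepsilon_n)+O(1)$ along a subsequence. For $\varepsilon_n\le r=|x-p_n|\le r_0$, (2.5) gives
$$r^2e^{w_n}=2+O\big((\varepsilon_n/r)^{1/2}+r\big).$$
On functions $r^{-1/2}z(\log r)$ supported in this annulus, the second variation equals $4\pi\int\big(\dot z^2-(\omega^2+b_n(t))z^2\big)\,dt$ with $\int|b_n|\,dt\le C$. The Prüfer angle of the associated ODE has derivative $\omega+O(|b_n|)$. By Sturm's theorem,
$$\operatorname{ind}(u_n)\ge\frac\omega\pi\log\frac1{\varepsilon_n}-C\ge\frac{\sqrt7}{4\pi}\|u_n\|_\infty-C',$$
a contradiction. ∎

## 7. Nondegeneracy is generic

Let $S\subset\Omega$ have $k\ge0$ points. Put $r=\operatorname{dist}(\cdot,S)$, or $r\equiv1$ if $k=0$. From now on $X$ and $Y$ are the spaces of functions on $\Omega$ with finite norms (5.1), and **elements of $X$ are required to be constant on $\partial\Omega$**. That constant will be $\log\lambda$. Note that $X\subset H^2(\Omega)$ and $Y\subset L^2(\Omega)$.

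For $p\in S$ fix a cutoff $\chi_p$, radial about $p$ and equal to $1$ near $p$. Take the supports disjoint and contained in $\Omega$.

Let $V$ be bounded away from $S$. Suppose that near each $p\in S$ it differs by $o(r^{-2})$ from one of the potentials of Lemma 5.1, centred at $p$. Apply that lemma to $\psi$ cut off in small balls, absorb the error, and use standard elliptic estimates elsewhere. This gives
$$\|\psi\|_X\le C\|(\Delta+V)\psi\|_Y+C\|\psi\|_{H^1(\{r>r_2\})}\tag{7.1}$$
for some $r_2>0$. The constants are uniform over families of potentials that satisfy the hypotheses uniformly.

For a solution $w$ with singular set $S$, put
$$L=\Delta+e^w,\qquad\widehat X=X\oplus\operatorname{span}\{\chi_p\partial_iw:\ p\in S,\ 1\le i\le3\}.$$
Since $L\partial_iw=0$, the operator $L$ maps $\widehat X$ to $Y$.

**Lemma 7.1.** The operators $\Delta,L:X\to Y$ are Fredholm of index $1-4k$. Hence $L:\widehat X\to Y$ has index $1-k$.

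*Proof.* Let $f\in Y$, and solve $\Delta\psi=f$ in $H^2\cap H^1_0$. Near $p$, subtract the solution of $\Delta\psi_1=\chi_pf$ given by Lemma 5.1. The difference is bounded and harmonic, so it is an affine function plus a smooth function that is $O(r^2)$.

Thus $\Delta$ is an isomorphism from $(X\cap H^1_0)\oplus\bigoplus_p\chi_p\cdot\{\text{affine functions}\}$ onto $Y$. Its index on $X$ is therefore $1-4k$.

By (7.1) and Rellich's theorem, $\Delta+se^w$ has finite-dimensional kernel and closed range for every $s\in[0,1]$. The index is constant along a continuous path of semi-Fredholm operators. ∎

Call $w$ *nondegenerate* if $L:\widehat X\to Y$ is onto. By Lemma 7.1, a nondegenerate singular solution has $k=1$, and $L$ is then an isomorphism.

### Charts

Fix $\Omega=\Omega_{\rho_0}$ and $S$. Let $\kappa$ be a cutoff that equals $1$ near $\partial\Omega$ and vanishes near $0$ and on the supports of the $\chi_p$. For $\rho$ near $\rho_0$ and small $\xi=(\xi_p)\in\mathbb R^{3k}$, put
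$$\Phi(x)=x+\kappa(x)\Big(\frac{\rho(x/|x|)}{\rho_0(x/|x|)}-1\Big)x+\sum_p\chi_p(x)\xi_p.$$
This is a diffeomorphism of $\overline\Omega$ onto $\overline\Omega_\rho$, and it is a translation near each $p$. For $\varepsilon\ge0$ and $\psi\in X$ define
$$w=\Big(\psi+\sum_p\chi_pU_\varepsilon(\cdot-p)\Big)\circ\Phi^{-1},\qquad\mathcal F_\varepsilon(\rho,\xi,\psi)=(\Delta w+e^w)\circ\Phi.$$
Near $p$ we have
$$\mathcal F_\varepsilon=\Delta\psi+e^{U_\varepsilon(\cdot-p)}(e^\psi-1).\tag{7.2}$$
By (2.6) and (5.2), $\mathcal F_\varepsilon$ is a smooth map into $Y$. Its derivatives are bounded for bounded $\psi$, uniformly in $\varepsilon\in[0,1]$. It is also smooth in $\varepsilon>0$.

By (5.2) and Lemma 4.1(i), the zeros of $\mathcal F_0$ are exactly the solutions of (G) in $\Omega_\rho$ with singular set $\{p+\xi_p\}$, where $\log\lambda=\psi|_{\partial\Omega}$. For $\varepsilon>0$, the zeros of $\mathcal F_\varepsilon$ give bounded, hence classical, solutions.

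At a zero, with $\mathbf v=\dot\Phi\circ\Phi^{-1}$, differentiation gives
$$D\mathcal F_\varepsilon[\dot\rho,\dot\xi,\dot\psi]=\Big[L\big(\dot\psi\circ\Phi^{-1}-\mathbf v\cdot\nabla w\big)\Big]\circ\Phi.\tag{7.3}$$
So $D_{\xi,\psi}\mathcal F_0$ is Fredholm, and it is onto exactly when $w$ is nondegenerate.

**Proposition 7.2.** Let $4\le m<\infty$. For a residual set of positive $\rho\in C^m(S^2)$, all classical and singular solutions in $\Omega_\rho$ are nondegenerate.

*Proof.* We first show that the full derivative $D\mathcal F_0$ is onto at every zero. Its range is closed and has finite codimension. An element of the annihilator is represented on $\Omega_\rho$ by a function $h$ that is square integrable away from the singular points.

Varying $\psi$ and using elliptic regularity, we find $Lh=0$ off the singular set and $h=0$ on $\partial\Omega_\rho$. Varying $\rho$ in (7.3) and applying Green's formula then gives
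$$\int_{\partial\Omega_\rho}\dot\rho(\theta)\,(\theta\cdot\nu)\,\partial_\nu w\,\partial_\nu h=0\qquad\text{for all }\dot\rho.$$
Here $\theta\cdot\nu>0$, and $\partial_\nu w<0$ by Hopf's lemma. So $\partial_\nu h=0$. The complement of the singular set is connected, so unique continuation gives $h=0$.

We now use the transversality theorem [S, ST]. Let a smooth map between separable Banach spaces depend on a parameter. Suppose that at every zero its full derivative is onto and its derivative in the unknown is Fredholm. Then, for a residual set of parameters, the derivative in the unknown is onto at every zero.

This applies in each chart, with $\psi$ ranging over all of $X$. For each $k$, the pairs $(\rho,S)$ form a separable metric space, so countably many charts cover them. The union of the exceptional sets over these charts and over all $k$ is meagre. ∎

## 8. The branch near a nondegenerate singular solution

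Let $(\lambda^*,u^*)$ be a nondegenerate singular solution in $\Omega=\Omega_{\rho_0}$, with singular point $p$. Write $\chi=\chi_p$, and centre the functions $U_\varepsilon$ at $p$. Then
$$w^*=u^*+\log\lambda^*=\chi U_0+\psi_0,\qquad\psi_0\in X,\quad\psi_0=O(r^\gamma).$$
Put $\mathcal A_\varepsilon=D_{\xi,\psi}\mathcal F_\varepsilon(\rho_0,0,\psi_0):\mathbb R^3\times X\to Y$. By assumption $\mathcal A_0$ is invertible.

**Lemma 8.1.** For small $\varepsilon$, the operator $\mathcal A_\varepsilon$ is invertible with uniformly bounded inverse. Moreover $\mathcal A_\varepsilon^{-1}\to\mathcal A_0^{-1}$ strongly as $\varepsilon\to0$.

*Proof.* We have $\mathcal A_\varepsilon(\xi,\psi)=(\Delta+V_\varepsilon)\psi+\mathcal B_\varepsilon\xi$, where $V_\varepsilon=e^{\chi U_\varepsilon+\psi_0}$. The term $\mathcal B_\varepsilon\xi$ is supported in $\operatorname{supp}\nabla\chi$, and $\mathcal B_\varepsilon\to\mathcal B_0$. Estimate (7.1) holds uniformly for the potentials $V_\varepsilon$.

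Suppose that $\varepsilon_n\to0$, $|\xi_n|+\|\psi_n\|_X=1$ and $\mathcal A_{\varepsilon_n}(\xi_n,\psi_n)\to0$. Any weak limit lies in $\ker\mathcal A_0=\{0\}$. So $\xi_n\to0$, and $\psi_n\to0$ in $H^1(\{r>r_2\})$. This contradicts (7.1). Hence $\mathcal A_\varepsilon$ is uniformly bounded below for small $\varepsilon$.

For $\varepsilon>0$ the potential $V_\varepsilon$ is bounded, so multiplication by it is compact from $X$ to $Y$. By Lemma 7.1, $\mathcal A_\varepsilon$ has index $(1-4)+3=0$. It is therefore invertible.

Finally, $\mathcal A_\varepsilon\to\mathcal A_0$ strongly by dominated convergence. With the uniform bound, this gives strong convergence of the inverses. ∎

**Proposition 8.2.** There is a neighbourhood $\mathcal N$ of $(0,\psi_0)$ such that, for all small $\varepsilon\ge0$, the map $\mathcal F_\varepsilon(\rho_0,\cdot,\cdot)$ has exactly one zero in $\mathcal N$. For $\varepsilon>0$ these zeros give a smooth curve of classical solutions $w_\varepsilon$ converging to $w^*$. They satisfy $\max w_\varepsilon=-2\log\varepsilon$ and
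$$\log\lambda_\varepsilon=\log\lambda^*+\operatorname{Re}(ab\,\varepsilon^{-\alpha})+o(\varepsilon^{1/2}),\qquad b\in\mathbb C\setminus\{0\}.\tag{8.1}$$

*Proof. The error term.* Let $L=\Delta+e^{w^*}$ and $g=L(\chi r^\alpha)$. Near $p$,
$$g=2r^{\alpha-2}(e^{\psi_0}-1)=O(r^{1.06-2}).$$
So $g$ lies in the complexification of $Y$. We claim that
$$\mathcal F_\varepsilon(\rho_0,0,\psi_0)=\operatorname{Re}(a\varepsilon^{-\alpha}g)+O_Y(\varepsilon^{0.51}).\tag{8.2}$$
Away from $p$ this follows from (2.5) and Taylor's formula. Near $p$, by (7.2) and $\mathcal F_0(\rho_0,0,\psi_0)=0$, the remainder equals
$$r^{-2}\Big[r^2e^{U_\varepsilon}-2-2\operatorname{Re}\big(a(r/\varepsilon)^\alpha\big)\Big](e^{\psi_0}-1).$$
The bracket is $O(\varepsilon/r)$ for $r\ge\varepsilon$ and $O((\varepsilon/r)^{1/2})$ for $r\le\varepsilon$. In both cases it is $O((\varepsilon/r)^{0.51})$. So the remainder is $O(\varepsilon^{0.51}r^{1.05-2})$. Since $\beta<1.05$, this proves (8.2).

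*Solving the equation.* Use Lemma 8.1, the uniform bounds on the second derivatives of $\mathcal F_\varepsilon$, and the contraction principle. They give a unique zero $(\xi_\varepsilon,\psi_\varepsilon)$ in a fixed ball $\mathcal N$. It depends smoothly on $\varepsilon>0$, and
$$(\xi_\varepsilon,\psi_\varepsilon-\psi_0)=-\mathcal A_\varepsilon^{-1}\mathcal F_\varepsilon(\rho_0,0,\psi_0)+O(\varepsilon)=\operatorname{Re}\big(a\varepsilon^{-\alpha}(\xi',\psi')\big)+o(\varepsilon^{1/2}),$$
where $(\xi',\psi')=-\mathcal A_0^{-1}g$. Taking boundary values gives (8.1) with $b=\psi'|_{\partial\Omega}$.

*The maximum.* For small $|x|$ we have $w_\varepsilon(p+\xi_\varepsilon+x)=U_\varepsilon(x)+O(|x|^\beta)$, uniformly in $\varepsilon$. Elsewhere $w_\varepsilon$ is uniformly bounded. So $p+\xi_\varepsilon$ is a critical point with value $-2\log\varepsilon$, and every global maximum point lies within $O(\varepsilon)$ of it.

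The rescalings at $(p+\xi_\varepsilon,\varepsilon)$ converge in $C^2_{loc}$ to $U$, whose only critical point is nondegenerate. Hence $p+\xi_\varepsilon$ is the global maximum point.

*Proof that $b\ne0$.* By (7.3), the function
$$\Psi=\chi r^\alpha+\psi'-\chi\,\xi'\cdot\nabla w^*$$
solves $L\Psi=0$ in $\Omega\setminus\{p\}$ and equals $b$ on $\partial\Omega$. Near $p$ we have $\psi'=O(r^\beta)$ and $\Delta\psi'=O(r^{\beta-2})$, hence $\nabla\psi'=O(r^{\beta-1})$. With Lemma 4.1(i) and $\theta=(x-p)/r$, this gives
$$\Psi=\frac{2\,\xi'\cdot\theta}{r}+r^\alpha+\mathcal R,\qquad|\mathcal R|+r|\nabla\mathcal R|=O(r^{\gamma-1}).$$
The vector field $\operatorname{Im}(\overline\Psi\nabla\Psi)$ is divergence free. We compute its flux through $\partial B_r(p)$.

* The first term of $\Psi$, paired with itself, contributes $0$.
* The cross terms between the first two vanish by parity.
* The term $r^\alpha$, paired with itself, contributes $4\pi\omega$.
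* All terms involving $\mathcal R$ are $O(r^{\gamma-1})$.

Letting $r\to0$, we obtain
$$\operatorname{Im}\Big(\bar b\int_{\partial\Omega}\partial_\nu\Psi\Big)=4\pi\omega\ne0.$$
Thus $b\neq0$. ∎

**Lemma 8.3.** Let $\rho_n\to\rho_0$ in $C^4$. Let $w_n$ be solutions in $\Omega_{\rho_n}$ that converge to $w^*$, with $p_n$ and $\varepsilon_n$ as in the proof of Theorem 2. Then $w_n$ is nondegenerate for large $n$. If $\rho_n=\rho_0$ for all $n$, then $w_n=w_{\varepsilon_n}$ for large $n$, where $w_{\varepsilon}$ means $w^*$ when $\varepsilon=0$.

*Proof.* Put $\xi_n=p_n-p$. Let $\Phi_n$ be the diffeomorphism associated with $(\rho_n,\xi_n)$, and put $\psi_n=w_n\circ\Phi_n-\chi U_{\varepsilon_n}$. Then $\psi_n\to\psi_0$ in $C^2$ away from $p$.

By Proposition 5.2, $\psi_n$ is bounded near $p$ in the norm (5.1) with an admissible exponent $\beta'>\beta$. So its $X$-norm on $B_s(p)$ is $O(s^{\beta'-\beta})$, uniformly in $n$. Hence $\psi_n\to\psi_0$ in $X$. Since $\mathcal F_{\varepsilon_n}(\rho_n,\xi_n,\psi_n)=0$, the last assertion follows from the uniqueness in Proposition 8.2.

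Next, $D_{\xi,\psi}\mathcal F_{\varepsilon_n}(\rho_n,\xi_n,\psi_n)-\mathcal A_{\varepsilon_n}\to0$ in norm. By Lemma 8.1 this derivative is onto $Y$ for large $n$. If $\varepsilon_n=0$, this is nondegeneracy.

If $\varepsilon_n>0$, consider $\Delta+e^{w_n}$ on $H^2$ functions with constant boundary values. By (7.3) its range contains $Y\circ\Phi_n^{-1}$, which is dense in $L^2$. The range is closed, so the operator is onto. ∎

## 9. Proof of Theorem 1

Let $\mathcal G$ be the set of $\rho$ for which all classical and singular solutions in $\Omega_\rho$ are nondegenerate.

**Openness and density.** Suppose that $\rho_n\to\rho\in\mathcal G$ in $C^4$, and that $(\lambda_n,u_n)$ is a degenerate solution in $\Omega_{\rho_n}$. If $\sup u_n\to\infty$ along a subsequence, Theorem 2 and Lemma 8.3 give a contradiction.

Otherwise a subsequence converges in $C^2$, either to a classical solution or to $(0,0)$. The limiting operator $\Delta+\lambda e^u$ is onto in both cases. Surjectivity is an open condition, so this is again a contradiction.

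Thus $\mathcal G$ is open in $C^4$. By Proposition 7.2 it is dense in every $C^m$ with $m<\infty$. Together with openness, this gives density in $C^\infty$.

Now fix $\rho\in\mathcal G$.

**Singular solutions.** Each singular solution has one singular point, by Lemma 7.1. Suppose there were an infinite sequence of distinct ones. By Theorem 2 a subsequence would converge to a singular solution, necessarily with $\varepsilon_n=0$. By Lemma 8.3 it would be eventually constant, which is absurd. So their number $J$ is finite.

**Large solutions.** Proposition 8.2 gives one curve for each singular solution, parametrized by $\tau=\max w=-2\log\varepsilon$. The curves have distinct limits, so they are disjoint for large $\tau$.

Every sequence of classical solutions with $\tau\to\infty$ has $\sup u\to\infty$. By Theorem 2 and Lemma 8.3, it has a subsequence lying on these curves. Hence the curves contain all classical solutions with $\tau>\tau_0$, for some $\tau_0$.

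Since $\varepsilon^{-\alpha}=e^{-\tau/4}e^{i\sqrt7\tau/4}$, formula (8.1) is the expansion in (b), with $A_j=\lambda_j^*|ab|>0$. The continuous function $\lambda(\tau)-\lambda_j^*$ therefore changes sign infinitely often as $\tau\to\infty$. This proves (b).

**The global picture.** By nondegeneracy and Lemma 7.1 with $k=0$, the classical solutions form a smooth one-dimensional manifold without boundary.

For $\lambda<c_1$, all solutions satisfy $0\le u\le C_1$, by (6.2). For $\lambda$ below some $\lambda_0\in(0,c_1)$, the map $u\mapsto\lambda(-\Delta)^{-1}e^u$ is a contraction of that set. So the solutions with $\lambda<\lambda_0$ form a single arc tending to $(0,0)$.

The set of solutions with $\lambda\ge\lambda_0$ and $\tau\le\tau_0$ is compact. Hence the manifold has finitely many components and exactly $J+1$ ends. Each component is either a circle or a line with two ends. So $J$ is odd, and the ends are joined in pairs. This proves (a) and (c). ∎
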